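\documentclass{llncs}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\E}{\mathrm{E}}

\begin{document}

\title{Correlated Equilibria of Single-Item Auctions with Independent Private Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study correlated equilibria of the first-price single-item auction when values are private and independent, but not identically distributed. Feldman, Lucier and Nisan showed that under full information correlated equilibria only mix Nash outcomes, and left the asymmetric Bayesian case open. We prove that, for any number of players, every strategic-form correlated equilibrium without overbidding has the outcome of the Bayes--Nash equilibrium. We need one mild condition on the lower tails, which holds for all finite supports and all continuous positive densities. The welfare guarantee for these equilibria thus improves from $63\%$ to $1-1/e^2\approx86\%$, which is tight.

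Neither hypothesis can be dropped. We construct correlated equilibria that are not mixtures of Nash equilibria, one with overbidding and one with irregular lower tails. The Bayes--Nash outcome without overbidding, in contrast, is unique for all bounded independent values.
\end{abstract}

\section{Introduction}

A correlated equilibrium lets the players coordinate through private signals. It describes what a bidding ring can arrange when it neither knows its members' values nor controls their bids. It also describes the long-run play of bidders who learn their strategies without swap regret. In an auction one would like to know whether such coordination changes who wins and at what price.

For the first-price auction with full information it does not. Feldman, Lucier and Nisan \cite{FLN16} proved that every correlated equilibrium is outcome-equivalent to a mixture of pure Nash equilibria. Without overbidding the outcome is unique \cite{DKT14}, and approximate versions appear in \cite{IS26,C26}. The authors of \cite{FLN16} left open whether correlated equilibria can be richer in asymmetric Bayesian settings.

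The positive results that we know of in Bayesian settings concern symmetric players. Lopomo, Marx and Sun \cite{LMS11} showed that a ring that cannot enforce bids gains nothing in certain simple environments. Ahunbay and Bichler \cite{AB25} proved uniqueness even among coarse equilibria, for symmetric differentiable strategies, when the common value distribution is strictly concave or the strategies are strictly increasing. There is further numerical evidence in \cite{B26}.

For a concrete asymmetric instance, let Alice's value be uniform on $[0,1]$ and Bob's on $[0,2]$. Before they learn their values, a mediator privately recommends a bidding function to each. This is correlated equilibrium in the strategic form of the game \cite{F93}. The Nash equilibrium of this auction is inefficient, so one might expect a mediator to find something better for both. Our main result says that he cannot change the outcome at all.

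Let $a$ be the largest of the players' lowest possible values. We call a prior \emph{tame} if at most one player's value exceeds $a$ almost surely, or if all such players have polynomial lower tails (Definition~\ref{def:tame}). Every prior with finite support is tame. So is every prior in which only one player has lowest value $a$, and every prior whose densities are bounded above and away from zero just above $a$.

\vspace{0.1in}
\noindent {\bf Theorem:} For every tame prior and any number of players, every correlated equilibrium without overbidding is outcome-equivalent to the Nash equilibrium. If two players have lowest value $a$, overbidding may be allowed.
\vspace{0.1in}

Here is the idea for Alice and Bob. Let $R_i(x)$ be the probability that player $i$ bids at most $x$ given the recommendation, divided by the same probability in the Nash equilibrium. If $R_1(x)>1$, then Alice bids $x$ with a higher value than she would in the Nash equilibrium. This is optimal only if she expects $R_2$ to be decreasing at $x$. Hence $\E[(R_1-1)\,dR_2]\le0$, and likewise $\E[(R_2-1)\,dR_1]\le0$. Adding the two, the potential $\E[(R_1-1)(R_2-1)]$ is nonincreasing in $x$. It vanishes at high prices. If it also vanishes at the lowest price, all of these inequalities are tight. Like the dual solutions of \cite{LMS11,AB25}, this is a weighted sum of incentive constraints, but it needs no symmetry or concavity.

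Jin and Lu \cite{JL22} proved that Nash equilibria attain a $1-1/e^2$ fraction of the optimal welfare. For correlated equilibria the known guarantee was $1-1/e$ \cite{ST13}, and the gap is listed as open in \cite{JL23}. We close it for the strategic form and tame priors. (The equilibrium notion of \cite{JL23} is more permissive than ours.)

\vspace{0.1in}
\noindent {\bf Corollary:} For tame priors, the price of anarchy of correlated equilibria without overbidding is exactly $1-1/e^2$.
\vspace{0.1in}

The classical uniqueness theorems for asymmetric Nash equilibria also restrict the lower tails, by assuming atoms \cite{MR03} or log-concavity \cite{L06}. For Nash equilibria we need no such restriction.

\vspace{0.1in}
\noindent {\bf Theorem:} For every prior, all Nash equilibria without overbidding are outcome-equivalent.
\vspace{0.1in}

One would therefore hope that the theorem of \cite{FLN16} extends to all independent priors, with no hypotheses. It does not, for two separate reasons.

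\vspace{0.1in}
\noindent {\bf Theorem:} There are correlated equilibria that are not outcome-equivalent to any mixture of Nash equilibria: one with three players, finite supports and overbidding, and one with four players, a prior that is not tame, and no overbidding.
\vspace{0.1in}

We do not know whether tameness is needed for two or three players. Our results also do not cover mediators who hear reports, or who inform each type separately. Signals that reveal something about the opponents' values are known to permit many more outcomes \cite{BBM17}.

\section{Preliminaries}

There are $n\ge2$ players. Their values $v_i$ are independent, nonnegative and bounded, with cumulative distribution functions $V_i$. Let $a_i$ be the smallest point of the support of $V_i$, and order the players so that $a=a_1\ge a_2\ge\dots\ge a_n$.

A mediator draws signals $(s_1,\dots,s_n)$ from standard Borel spaces, independently of the values. Player $i$ sees $s_i$ and $v_i$ and submits a bid $b_i\ge0$, possibly using private randomness. A highest bidder wins and pays his bid. There is \emph{no overbidding} if $b_i\le v_i$ almost surely for all $i$.

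For any family $f_1,\dots,f_n$ we write $f_{-i}=\prod_{j\ne i}f_j$. Derivatives are taken from the right. Define the following functions, which depend on $s_i$:
\begin{gather*}
G_i(x)=\Pr[b_i\le x\mid s_i],\qquad Q_i(x)=\E[G_{-i}(x)\mid s_i],\\
U_i(v)=\max_{x\ge0}\,(v-x)Q_i(x).
\end{gather*}
Statements about them are meant for almost every signal.

\begin{definition}
The signals and strategies form a \emph{correlated equilibrium} if, for every $i$,
\begin{equation}\label{eq:ce}
\E[(v_i-b_i)\cdot1_{i\text{ wins}}]\ge\E[U_i(v_i)].
\end{equation}
A \emph{Nash equilibrium} is a correlated equilibrium with constant signals.
\end{definition}

\begin{definition}\label{def:tame}
$V_i$ has a \emph{polynomial tail} if there are $0<k\le k'<\infty$ such that, for all $\lambda>1$,
\[
\lambda^{k}\le\liminf_{t\downarrow0}\frac{V_i(a+\lambda t)}{V_i(a+t)}\le\limsup_{t\downarrow0}\frac{V_i(a+\lambda t)}{V_i(a+t)}\le\lambda^{k'}.
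\]
The prior is \emph{tame} if $V_i(a)=0$ for at most one $i$, or if every $V_i$ with $V_i(a)=0$ has a polynomial tail.
\end{definition}

\subsection{Tie Breaking}

We allow every tie-breaking rule, including random rules that depend on values and signals. Under any rule, the right side of \eqref{eq:ce} is the supremum of what player $i$ can earn, since he can raise a bid slightly to win a tie. So \eqref{eq:ce} is the usual equilibrium condition.

The left side of \eqref{eq:ce} is at most $\E[(v_i-b_i)^+Q_i(b_i)]$, which is at most the right side. Hence, almost surely, $(v_i-b_i)^+Q_i(b_i)=U_i(v_i)$, the winner does not overbid, and
\begin{equation}\label{eq:tie}
\text{a highest bidder whose value exceeds his bid wins.}
\end{equation}
The \emph{outcome} consists of the winner's name, his value and the price. We omit the name when the price equals the value, since it then depends on the tie-breaking rule. Two equilibria are \emph{outcome-equivalent} if their outcomes have the same distribution. They then have the same revenue, welfare and interim utilities.

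\subsection{Best Responses and the Winning Price}

Fix a correlated equilibrium without overbidding. Let $F$ be the cumulative distribution of the price, so that $F=\E[G_iQ_i]$ for every $i$. Put
\[
m_i=\inf\{x\ge0: Q_i(x)>0\},\qquad \bar Q_i(x)=\inf_{v>x}\frac{U_i(v)}{v-x}.
\]
A number $t$ \emph{separates at $x$} if, given $s_i$, values below $t$ almost surely bid at most $x$ and values above $t$ almost surely bid more than $x$. This implies $V_i(t-)\le G_i(x)\le V_i(t)$.

\begin{lemma}\label{lem:env}
\begin{enumerate}
\item[(a)] $Q_i\le\bar Q_i\le1$, with $\bar Q_i=Q_i$ on $[0,m_i]$. The function $\bar Q_i$ is nondecreasing and absolutely continuous on $[m_i,\infty)$, and $1/\bar Q_i$ is convex on $(m_i,\infty)$.
\item[(b)] Almost surely, if $v_i>m_i$ then $m_i\le b_i<v_i$ and $\bar Q_i(b_i)=Q_i(b_i)>0$.
\item[(c)] For $x>m_i$, the value $\varphi_i(x)=x+\bar Q_i(x)/\bar Q_i'(x)\in(x,\infty]$ separates at $x$.
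\end{enumerate}
\end{lemma}

\begin{proof}
We have $U_i(v)>0$ exactly when $v>m_i$, and then $U_i(v)\le(v-m_i)Q_i(v)$. Thus $\bar Q_i=Q_i$ on $[0,m_i]$, and $\bar Q_i$ is right-continuous at $m_i$. For $x>m_i$ we have $1/\bar Q_i(x)=\sup_{v>m_i}(v-x)/U_i(v)$, a supremum of decreasing affine functions. This gives (a). Part (b) follows from $(v_i-b_i)Q_i(b_i)=U_i(v_i)>0$.

By convexity $\varphi_i$ is nondecreasing. A value $v>m_i$ bids a maximizer of $(v-x)\bar Q_i(x)$, and the derivative of this function has the sign of $v-\varphi_i(x)$. A value $v\le m_i$ bids at most $m_i$. This gives (c). \qed
\end{proof}

Adapting a term of \cite{JL22}, call player $i$ a \emph{monopolist at $z$} if $G_i(z)>V_i(z)$.

\begin{lemma}\label{lem:mono}
Suppose that $F(z-)=0$. Then, almost surely:
\begin{enumerate}
\item[(a)] If $G_i(z)>0$, then $\bar Q_i(z)=Q_i(z)$.
\item[(b)] If all $G_j(z)$ are positive, there is at most one monopolist at $z$.
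\item[(c)] If the equilibrium is Nash, $z$ is its lowest price and $V_i(z)=0$, then no player other than $i$ is a monopolist at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely $G_i(z-)Q_i(z-)=0$. If $Q_i(z-)=0$, then (a) follows from Lemma~\ref{lem:env}(a). Otherwise $z>m_i$ is an atom of $G_i$, and Lemma~\ref{lem:env}(b) applies.

On the event in (b), every $Q_i(z)$ is almost surely positive. So values above $z$ make bids that can win, and these are at least $z$. Two monopolists would then tie at $z$ with positive probability, contrary to \eqref{eq:tie}.

In (c), values above $z$ have positive utility, so a monopolist $j$ has $G_{-j}(z)>0$. Then all $G_l(z)$ are positive and $i$ is a monopolist. By (b), $j=i$. \qed
\end{proof}

\subsection{Nash Equilibria}

The next two lemmas are essentially known; see \cite{L96,JSSZ02} for the first and \cite{JL22} for the second. We prove them in the Appendix in the form that we need.

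\begin{lemma}\label{lem:exist}
Every prior has a Nash equilibrium without overbidding, for some tie-breaking rule. If uniformly bounded priors converge weakly, then along a subsequence the bid distributions of such equilibria converge weakly to those of such an equilibrium of the limit prior.
\end{lemma}

\begin{lemma}\label{lem:nash}
Let $H_1,\dots,H_n$ be the bid distributions of a Nash equilibrium without overbidding. Let $H=\prod_jH_j$, and let $\gamma\le\beta$ be the endpoints of its support. Put $A_i=\{x>\gamma: H_i(y)<H_i(x)\text{ for all }y<x\}$.
\begin{enumerate}
\item[(a)] Each $H_i$ is locally Lipschitz on $(\gamma,\infty)$. Each $x\in(\gamma,\beta]$ lies in at least two of the sets $A_i$.
\item[(b)] $1/H_{-i}$ is convex on $(\gamma,\infty)$. The function $\psi_i(x)=x+H_{-i}(x)/H_{-i}'(x)$ is nondecreasing there, and $\psi_i(x)$ separates at $x$.
\item[(c)] $\psi_i$ is strictly increasing on each subinterval of $(\gamma,\beta)$ where $H_i$ is constant.
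\end{enumerate}
\end{lemma}

\section{Correlated Equilibrium}

We compare a correlated equilibrium with one fixed Nash equilibrium. To control the lowest prices, we obtain the latter as a limit of equilibria in which every player bids $0$ with positive probability.

For $\epsilon\in(0,1)$, let $H_1^\epsilon,\dots,H^\epsilon_n$ be a Nash equilibrium without overbidding for the distributions $\max\{V_i,\epsilon\}$ on $[0,\infty)$. Its lowest price is $0$. By Lemma~\ref{lem:exist} we can fix a sequence $\epsilon\to0$ along which these converge to a Nash equilibrium $H_1,\dots,H_n$ for the original prior. From now on $H,\gamma,\beta,\psi_i,A_i$ refer to this limit, and we set $P_i=H_{-i}$. On $(\gamma,\infty)$ we have
\begin{equation}\label{eq:bench}
\begin{gathered}
V_i(x)\le V_i(\psi_i(x)-)\le H_i(x)\le V_i(\psi_i(x)),\qquad \frac{P_i'(x)}{P_i(x)}=\frac1{\psi_i(x)-x},\\
H_{-i}\le P_i\le1,\qquad P_i=H_{-i}\quad dH_i\text{-almost everywhere}.
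\end{gathered}
\end{equation}

We give the perturbed equilibria the same properties, with respect to the \emph{original} $V_i$. Let $\tilde\psi_i$ be the function of Lemma~\ref{lem:nash}(b) for $H^\epsilon$, let $t_i=\min\{v:V_i(v)\ge\epsilon\}$, and set
\[
\psi_i^\epsilon=\max\{\tilde\psi_i,t_i\},\qquad P_i^\epsilon(x)=\exp\Bigl(-\int_x^\infty\frac{dy}{\psi_i^\epsilon(y)-y}\Bigr).
\]
Where $\tilde\psi_i\ge t_i$, we have $P_i^\epsilon=H^\epsilon_{-i}$. Where $\tilde\psi_i<t_i$, we have $H_i^\epsilon=\epsilon\in[V_i(t_i-),V_i(t_i)]$. So $(H_i^\epsilon,P_i^\epsilon,\psi_i^\epsilon)$ satisfies \eqref{eq:bench} on $(0,\infty)$. For fixed $x>\gamma$ and small $\epsilon$ we have $H_i^\epsilon(x)>\epsilon$, and so $P_i^\epsilon(x)=H_{-i}^\epsilon(x)\to H_{-i}(x)$. We call $H$ and the $H^\epsilon$ \emph{benchmarks}.

\subsection{The Potential}

Fix a correlated equilibrium without overbidding. Given a benchmark, define
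\begin{gather*}
R_i=G_i/H_i,\qquad R=\prod\nolimits_jR_j,\qquad S_i=\bar Q_i/P_i,\qquad K=F/H=\E[R],\\
\alpha_i=\E[S_i(R_i-1)],\qquad \Psi=1-K+\sum\nolimits_i\alpha_i,\qquad D=\sum\nolimits_i\E\bigl[|R_i-1|\,|S_i'|\bigr].
\end{gather*}
We write $\Psi^\epsilon$ when the benchmark is $H^\epsilon$. Then $\Psi^\epsilon(x)\to\Psi(x)$ for every $x>\gamma$. Let $\mu_i(dx)$ be the probability that player $i$ wins at a price in $dx$ that is below his value.

\begin{lemma}\label{lem:pot}
For every benchmark, $d\Psi\le-D\,dx$ on the interval where \eqref{eq:bench} holds. In particular $\Psi$ is nonincreasing and $\Psi(x)\ge\int_x^\infty D\ge0$.
\end{lemma}

\begin{proof}
Fix $i$ and $s_i$. Let $G_i^+$ be the conditional law of $b_i$ restricted to the event $v_i>b_i$. We claim that, as measures,
\begin{equation}\label{eq:path}
d[S_i(R_i-1)]\le\frac{Q_i}{H}\Bigl(dG_i^+-G_i\frac{dH_i}{H_i}\Bigr)-|R_i-1|\,|S_i'|\,dx.
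\end{equation}
Below $m_i$ both sides vanish. At $m_i$, the jump on the left is
\[
\frac{Q_i\,(G_i-H_i)}{P_iH_i}\le\frac{Q_i\,(G_i-V_i)}{H},
\]
and $G_i(m_i)-V_i(m_i)=G_i^+(\{m_i\})$ by Lemma~\ref{lem:env}(b).

Above $m_i$, the left side of \eqref{eq:path} equals
\[
\frac{\bar Q_i\,dG_i}{P_iH_i}-\frac{\bar Q_iG_i}{P_iH_i}\,\frac{dH_i}{H_i}+(R_i-1)S_i'\,dx.
\]
In the first term, $\bar Q_i\,dG_i=Q_i\,dG_i^+$ by Lemma~\ref{lem:env}(b), and $P_iH_i\ge H$. In the second, $\bar Q_i\ge Q_i$, and $P_iH_i=H$ almost everywhere for $dH_i$. For the third, note that
\[
\frac{S_i'}{S_i}=\frac1{\varphi_i-x}-\frac1{\psi_i-x}.
\]
If $\varphi_i>\psi_i$, then $S_i'<0$ and $G_i\ge V_i(\varphi_i-)\ge V_i(\psi_i)\ge H_i$. If $\varphi_i<\psi_i$, then $S_i'>0$ and $G_i\le H_i$ in the same way. Hence $(R_i-1)S_i'=-|R_i-1|\,|S_i'|$, which proves \eqref{eq:path}.

We now take expectations; on compact intervals $R_i$ and $S_i$ have uniformly bounded variation. We have $\E[Q_iG_i]=F$, and $\E[Q_i\,dG_i^+]=\mu_i$ by \eqref{eq:tie}. Since $\sum_i\mu_i\le dF$,
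\[
\sum_id\alpha_i\le\frac1H\Bigl(dF-F\sum_i\frac{dH_i}{H_i}\Bigr)-D\,dx=dK-D\,dx.
\]
Finally, $\Psi(x)=0$ when $x$ exceeds all values. \qed
\end{proof}

\subsection{The Lowest Price}

Suppose that $F(z-)=0$ and that the benchmark has $H(z)>0$. Then $\Psi$ is defined and right-continuous at $z$. Put $\theta_j=H_{-j}(z)/P_j(z)\in(0,1]$. At $z$ we have $S_j\ge\theta_j\E[R_{-j}\mid s_j]$. By Lemma~\ref{lem:mono}(a), equality holds unless $R_j=0$. Therefore
\begin{equation}\label{eq:phi}
\Psi(z)\le\E[\Phi],\qquad\text{where}\quad\Phi=1-R+\sum\nolimits_j\theta_jR_{-j}(R_j-1)\ \text{ at }z.
\end{equation}

\begin{lemma}\label{lem:bdry}
If $F(z-)=0$, then $\Psi^\epsilon(z)\le1$. If moreover $i$ is the only player with $V_i(z)=0$, then $\Psi^\epsilon(z)\le1-V_{-i}(z)/P_i^\epsilon(z)$.
\end{lemma}

\begin{proof}
Choose a player $l$ with $R_l=0$ if there is one. Otherwise choose the monopolist at $z$, or any player if there is none. For $j\ne l$, either $R_{-j}=0$, or $G_j=V_j$ and so $R_j\le1$. Hence
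\[
\Phi\le1-R+\theta_l(R-R_{-l})\le1-\theta_lR_{-l}\le1-V_{-l}(z)/P^\epsilon_l(z).
\]
Under the second hypothesis we always have $l=i$. \qed
\end{proof}

Taking $z=0$ shows that $\int_0^\infty D\le1$ for every $H^\epsilon$. In the limit, $\Psi\le1$ on $(\gamma,\infty)$. The first of these bounds already excludes prices below $\gamma$.

\begin{lemma}\label{lem:floor}
$F(\gamma-)=0$.
\end{lemma}

\begin{proof}
Suppose that $F(p)>0$ for some $p<\gamma$. We first find a player $j$ such that
\begin{equation}\label{eq:j}
H_j(\gamma-\delta)<V_j(\gamma+\delta)\quad\text{for all }\delta>0.
\end{equation}
Some player $i$ has $H_i(\gamma-)=0$. Then $a_i\ge\gamma$, and $\gamma$ lies in the support of $H_i$. If $a_i=\gamma$, take $j=i$. If $a_i>\gamma$, then by upper semicontinuity $\gamma$ maximizes $(v-x)H_{-i}(x)$ for some $v>\gamma$. So $H_{-i}(y)<H_{-i}(\gamma)$ for all $y<\gamma$, and the same holds for some factor $H_j$. Lemma~\ref{lem:mono}(c) gives $H_j(\gamma)=V_j(\gamma)$, and \eqref{eq:j} follows.

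For some $u>0$, the event $B=\{Q_j(p)\ge u\}$ has positive probability. Let $\eta=u(\gamma-p)/3$ and $x_1=\gamma-\eta$. On $B$, every value $v\ge x_1$ has $U_j(v)\ge2\eta$ and so bids at most $v-2\eta$. Thus $G_j(x_1)\ge V_j(\gamma+\eta)$ on $B$.

Take $\delta\in(0,\eta)$ such that $H_j$ is continuous at $x_2=\gamma-\delta$. By \eqref{eq:j} there is $\kappa<1$ with $H_j^\epsilon(x_2)<\kappa V_j(\gamma+\delta)$ for all small $\epsilon$. Use the benchmark $H^\epsilon$. On $(x_1,x_2)$ we then have $\psi_j^\epsilon\le\gamma+\delta$, and $R_j\ge1/\kappa$ on $B$. The first fact gives
\[
P_j^\epsilon(x_1)\le(2\delta/\eta)\,P_j^\epsilon(x_2).
\]
Since $\delta$ can be arbitrarily small, $P_j^\epsilon(x_1)\to0$. Now fix $\delta\le u\eta/4$. On $B$,
\[
S_j(x_1)-S_j(x_2)\ge\frac u{P_j^\epsilon(x_1)}-\frac1{P_j^\epsilon(x_2)}\ge\frac u{2P_j^\epsilon(x_1)}.
\]
Hence $\int_{x_1}^{x_2}D\ge\Pr[B]\,(1/\kappa-1)\,u/(2P_j^\epsilon(x_1))\to\infty$, a contradiction. \qed
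\end{proof}

From here on, the benchmark is $H$ unless a superscript says otherwise.

\begin{lemma}\label{lem:zero}
If $V_i(\gamma)=0$ for at most one player, then $\Psi=0$ on $(\gamma,\infty)$. Otherwise $\gamma=a$ and $H_{-j}(\gamma)=0$ for all $j$, and the same conclusion holds if the prior is tame.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pot} it suffices to show that $\Psi(\gamma+)\le0$.

\noindent{\bf Case 1:} All $V_j(\gamma)$ are positive. Apply \eqref{eq:phi} at $z=\gamma$, with all $\theta_j=1$. We have $R_j=1$ except possibly for the monopolist $l$ of the correlated equilibrium and the monopolist $i$ of $H$. If these are two different players, then $R_l\ge1\ge R_i$ and $\Phi=(R_l-1)(R_i-1)\le0$. Otherwise $\Phi=0$.

\noindent{\bf Case 2:} Exactly one player $i$ has $V_i(\gamma)=0$. For $x>\gamma$, Lemmas~\ref{lem:pot} and~\ref{lem:bdry} give
\[
\Psi^\epsilon(x)\le\Psi^\epsilon(\gamma)\le1-V_{-i}(\gamma)/P_i^\epsilon(x).
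\]
So $\Psi(x)\le1-V_{-i}(\gamma)/H_{-i}(x)$. By Lemma~\ref{lem:mono}(c), this tends to $0$ as $x\downarrow\gamma$.

\noindent{\bf Case 3:} At least two players have $V_i(\gamma)=0$. Then $a\ge\gamma$. By Lemma~\ref{lem:mono}(c), $H$ has no monopolist at $\gamma$, so $H_{-j}(\gamma)=0$ for all $j$. If $a>\gamma$, then in $H$ the utility of player $1$ is bounded away from zero. His bids are then bounded away from $\gamma$, contrary to the definition of $\gamma$. So $\gamma=a$, and the following proposition completes the proof. \qed
\end{proof}

\begin{proposition}\label{prop:tail}
In Case 3, if the prior is tame then $\Psi(\gamma+)\le0$.
\end{proposition}

The proof appears in the Appendix. With polynomial tails, a ratio $R_j$ that stays away from $1$ makes $D(x)$ of order at least $1/(x-\gamma)$, which is not integrable. This is the only use of tameness.

\subsection{The Outcome}

\begin{lemma}\label{lem:rigid}
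If $\Psi=0$ on $(\gamma,\infty)$, then the correlated equilibrium is outcome-equivalent to $H$.
\end{lemma}

\begin{proof}
Every inequality in the proof of Lemma~\ref{lem:pot} is now tight. So on $(\gamma,\infty)$ we have $dF=\sum_i\mu_i$, and for every $i$:
\begin{enumerate}
\item[(i)] $d\alpha_i=(\mu_i-F\,dH_i/H_i)/H$.
\item[(ii)] $\sigma_i:=\E[(\bar Q_i-Q_i)G_i]/H\ge0$ vanishes $dH_i$-almost everywhere.
\item[(iii)] Almost surely, for almost every $x>m_i$, either $G_i=H_i$ or $\varphi_i=\psi_i$.
\item[(iv)] Almost surely, if $m_i>\gamma$ and $Q_i(m_i)>0$, then $H_i(m_i)=V_i(m_i)$.
\end{enumerate}
Put $c_i=\E[S_i]$. Then $\sigma_i=\alpha_i+c_i-K$, and $K-1=\sum_i\alpha_i$.

\emph{Step 1: $\alpha_i=0$ on every open interval where $H_i$ is constant.} By Lemma~\ref{lem:nash}(c), for almost every $x$ in the interval $\psi_i(x)$ is infinite or is a continuity point of $V_i$. At such points $\varphi_i=\psi_i$ forces $G_i=H_i$. So $S_i(R_i-1)=0$ almost everywhere by (iii), and $\alpha_i$ is right-continuous.

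\emph{Step 2: the measure $dc_i$ vanishes on $A_i$.} Suppose that $S_i'(x)\ne0$ at a point where (iii) holds. Then $\varphi_i\ne\psi_i$ and $G_i=H_i$, so $V_i$ is constant between $\varphi_i(x)$ and $\psi_i(x)$, with value $H_i(x)$. There are only countably many such levels, and $H_i$ is injective on $A_i$. Hence $S_i'=0$ almost everywhere on $A_i$.

For $x\in A_i$ and $y$ just below $x$ we have $\psi_i(y)>x$, so $H_i(x)>H_i(y)\ge V_i(x)$. By (iv), $S_i$ has no jump in $A_i$.

\emph{Step 3: $K$ and all $\alpha_i$ are continuous.} Write $\Delta$ for the jump at $x$. By (i), $\Delta\alpha_i\ge0$, and these jumps sum to $\Delta K$. If $x\in A_i$, then $\sigma_i(x-)=0$ by (ii), so $0\le\sigma_i(x)=\Delta\alpha_i-\Delta K$. For $x\le\beta$ this holds for two players, which forces all jumps to be zero. For $x>\beta$, Step 1 applies.

\emph{Step 4: the price and the winner above $\gamma$.} By Step 3, $\sigma_i=0$ on $A_i$. The gaps between points of $A_i$ are intervals $(x_1,x_2]$ with $x_1\in A_i$, and $\sigma_i(x_2)=0$ by (ii) and right-continuity. Each gap therefore has $d\sigma_i$-measure zero, and so $d\sigma_i$ vanishes on $A_i$. By Step 2, $d\alpha_i=dK$ on $A_i$. By Steps 1 and 3, $d\alpha_i=0$ off $A_i$. Summing over $i$ gives
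\[
dK=N\,dK,\qquad N(x)=|\{i:x\in A_i\}|.
\]
By Lemma~\ref{lem:nash}(a), $N$ never equals $1$. Hence $dK=0$ and $d\alpha_i=0$, so $K=1$ and $\alpha_i=0$. Now (i) gives $\mu_i=H_{-i}\,dH_i$, as in the Nash equilibrium.

\emph{Step 5: the winner's value.} By (iii), $\psi_i(x)$ separates at almost every $x>\max\{m_i,\gamma\}$. Indeed, if $\varphi_i\neq\psi_i$, then $V_i$ equals $G_i(x)$ between them, so the values that bid at most $x$ are those up to the smaller of the two. The measure $\mu_i$ is atomless and carried by $A_i$. By Step 2, a winning bid above $\gamma$ therefore almost surely exceeds $m_i$. So when $i$ wins at a price $b>\gamma$, his value is almost surely $\psi_i(b)$.

The price $\gamma$ has probability $F(\gamma)=H(\gamma)$, by Lemma~\ref{lem:floor}. Suppose this is positive. By Lemma~\ref{lem:mono}(a), $\E[\bar Q_iG_i]=H$ at $\gamma$. Together with $\alpha_i(\gamma+)=0$, this gives $\E[\bar Q_i(\gamma)]=H_{-i}(\gamma)$. For $B\subseteq(\gamma,\infty)$, player $i$ wins at price $\gamma$ with a value in $B$ with probability
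\[
\E\bigl[\bar Q_i(\gamma)\Pr[b_i\le\gamma,\ v_i\in B\mid s_i]\bigr].
\]
Let $t=\psi_i(\gamma+)$. By separation, this measure is $H_{-i}(\gamma)\,dV_i$ on $(\gamma,t)$ and zero above $t$. Its total mass is $H_{-i}(\gamma)(H_i(\gamma)-V_i(\gamma))$. It is thus determined by $H$. In all other sales at price $\gamma$, the value equals the price. \qed
\end{proof}

When two players share the largest lowest value, overbidding adds nothing. The proof, which adapts an argument of \cite{FLN16}, is in the Appendix.

\begin{lemma}\label{lem:over}
If $a_1=a_2$, every correlated (respectively, Nash) equilibrium is outcome-equivalent to one without overbidding.
\end{lemma}

Lemmas~\ref{lem:zero}, \ref{lem:rigid} and~\ref{lem:over} together give the main theorem.

\begin{theorem}\label{thm:main}
If the prior is tame, every correlated equilibrium without overbidding is outcome-equivalent to the Nash equilibrium $H$. If in addition $a_1=a_2$, the same holds for every correlated equilibrium.
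\end{theorem}

\section{Nash Equilibrium and the Price of Anarchy}

For Nash equilibria we can replace Proposition~\ref{prop:tail} by a sliding argument. Comparing one equilibrium with a translate of another is an idea of Lebrun \cite{L06}. We translate only the bids, which requires nothing of the prior.

\begin{theorem}\label{thm:unique}
For every prior, all Nash equilibria without overbidding are outcome-equivalent. If $a_1=a_2$, all Nash equilibria are outcome-equivalent.
\end{theorem}

\begin{proof}
Let $G_1,\dots,G_n$ be a Nash equilibrium without overbidding. By Lemmas~\ref{lem:zero}--\ref{lem:over}, it suffices to show that $\Psi\le0$ in Case 3. There $\gamma=a$, so by Lemma~\ref{lem:floor} and no overbidding, $\gamma$ is also the lowest price of $G$. Lemma~\ref{lem:mono}(c) gives $G_{-i}(\gamma)=0$ for all $i$. Lemma~\ref{lem:nash}(b) then gives $\bar Q_i=G_{-i}$, so
\[
\Psi=1+(n-1)R-\sum\nolimits_iR_{-i}.
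\]

Suppose that $R_{-i}(x_0)>1$ for all $i$. Put $\rho_i(x)=G_i(x)/H_i(x+\delta)$ and $f=\min_i\rho_{-i}$, where $\delta>0$ is so small that $f(x_0)>1$. Wherever $f>1$, a minimizing player $i$ has the largest $\rho_i$, so $\rho_i>1$. This implies $\varphi_i(x)\ge\psi_i(x+\delta)$, and hence
\[
(\log\rho_{-i})'=\frac1{\varphi_i(x)-x}-\frac1{\psi_i(x+\delta)-x-\delta}\le0.
\]
As $f$ is locally Lipschitz, $f\ge f(x_0)>1$ on $(\gamma,x_0]$. Then $G_{-i}(\gamma)\ge H_{-i}(\gamma+\delta)>0$, a contradiction. Exchanging $G$ and $H$ shows that the $R_{-i}(x_0)$ cannot all be less than $1$ either.

So at every point there are $i\ne l$ with $R_{-i}\ge1\ge R_{-l}$. By the inequality of arithmetic and geometric means,
\[
\sum_jR_{-j}-1\ge R_{-i}R_{-l}+\sum_{j\ne i,l}R_{-j}\ge(n-1)R.
\]
Thus $\Psi\le0$. \qed
\end{proof}

Jin and Lu \cite{JL22} proved that, with independent values, every Nash equilibrium of the first-price auction has welfare at least $(1-1/e^2)\E[\max_iv_i]$. They also showed that the constant is tight, using instances without overbidding in which $a_1>a_2$. These instances are tame. Their tie-breaking rules depend only on the bids. This covers $H$, which remains an equilibrium when ties go to its monopolist at $\gamma$, if any. Theorem~\ref{thm:main} therefore gives the following.

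\begin{corollary}
For tame priors, every correlated equilibrium without overbidding has welfare at least a $1-1/e^2$ fraction of the optimum. This is tight.
\end{corollary}

\section{Richer Correlated Equilibria}

We now show that neither hypothesis of Theorem~\ref{thm:main} can be removed. In the first construction, a player who never wins acts as a reserve price that only one opponent sees.

\begin{theorem}
There is a three-player prior with finite support, and a correlated equilibrium with overbidding, whose outcome is not a mixture of the outcomes of Nash equilibria, with or without overbidding.
\end{theorem}

\begin{proof}
Alice has value $1$ and Carol has value $0$. Bob has value $1$ with probability $1/3$, and $0$ otherwise. Ties go to Alice. The mediator draws $x$ from the cumulative distribution $1/(2-2x)$ on $[0,1/2]$ and tells it to Alice and Carol, who both bid $x$. Bob bids $0$ with value $0$, and uniformly on $[0,1/2]$ with value $1$.

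With value $1$, Bob earns $1/2$ from every bid in $(0,1/2]$ and no more from any other. Alice loses if she bids below $x$. A bid $y\in[x,1/2]$ earns her $\frac23(1-y^2)$, which is decreasing in $y$, and higher bids earn less. Players with value $0$ never win. So this is a correlated equilibrium, and Alice's expected utility exceeds $1/2$.

In a Nash equilibrium, let $h$ be the top of Alice's bid support. Her utility is at most $(1-h)^+$. Carol does not bid above $h$, since otherwise a player with value $0$ would sometimes win at a positive price. So Bob with value $1$ earns at least $(1-h)^+$, which is at least Alice's utility. This inequality is preserved by mixtures, and our equilibrium violates it. \qed
\end{proof}

The second construction keeps the potential at a positive constant all the way down to price $0$. A player's ratio $R_i$ is forced to equal $1$ only at the bids where his value changes. We therefore let two pairs of players take turns carrying the correlation.

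\begin{theorem}
There is a four-player prior, and a correlated equilibrium without overbidding or ties, whose outcome is not a mixture of the outcomes of Nash equilibria, with or without overbidding.
\end{theorem}

\begin{proof}
Let $q=2/3$, $\rho=1/10$, $\tau=1/200$, and $I_k=(q^{k+1},q^k]$ for $k\ge0$.

\emph{The prior.} For $x>q$ let $\psi_i(x)=4$. On $I_k$ with $k\ge1$ we use the two values $4q^k$ and $4q^{k-1}$. Let $\psi_1=\psi_2$ be the one with the even exponent, and $\psi_3=\psi_4$ the other. Put $r_i=1/(\psi_i-x)$ and $h_i=\frac13\sum_jr_j-r_i$.

On $I_k$, every $r_i$ is at least $1/(6q^k)$, and any two are within a factor $5/3$. Hence $h_i\ge1/(54q^k)$. Define $H_i$ by $H_i(1)=1/(1+\tau/2)$ and $H_i'/H_i=h_i$, stopping at the common point where all $H_i$ reach $1$. Then $H_i(0+)=0$ and $H_{-i}'/H_{-i}=r_i$. Let $V_i$ be the law of $\psi_i(b)$ for $b\sim H_i$. Since $\psi_i$ is nondecreasing, $H$ is a Nash equilibrium for this prior. All $a_i$ equal $0$, so by Theorem~\ref{thm:unique} every Nash equilibrium has price distribution $H$.

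\emph{The signals.} The mediator draws $s\in\{-1,1\}^4$ with probability
\[
\tfrac1{16}\Bigl(1-\rho\tau\sum\nolimits_js_j+\rho(s_1+s_3)(s_2+s_4)\Bigr).
\]
Expanding the product shows that, for any numbers $t_j$,
\begin{equation}\label{eq:ab}
\E\Bigl[\prod_{j\ne1}(1+t_js_j)\Bigm|s_1\Bigr]=\frac{A+Bs_1}{1-\rho\tau s_1},
\end{equation}
where $A=1-\rho\tau(t_2+t_3+t_4)+\rho t_3(t_2+t_4)$ and $B=\rho(t_2+t_4-\tau)$. The formulas for the other players are obtained by rotating the indices.

\emph{Bids up to $1$.} Let $\lambda$ be continuous on $(0,1]$ and linear on each $I_k$. Set $\lambda(1)=1/2$, $\lambda(q^k)=1$ for odd $k$, and $\lambda(q^k)=0$ for even $k\ge2$. Put $\lambda_1=\lambda_2=\lambda$ and $\lambda_3=\lambda_4=1-\lambda$, and define
\[
G_i(x)=H_i(x)\bigl(1+\tau\lambda_i(x)s_i\bigr).
\]
This is increasing, since on $I_k$ the logarithmic derivative of the second factor has absolute value at most $3/(199q^k)<h_i$. Moreover $\lambda_i=0$ wherever $\psi_i$ jumps, so $G_i=H_i$ at those points. We may therefore let each bid $x$ be made by the value $\psi_i(x)$, consistently with $V_i$.

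Since $\lambda_1+\lambda_3=\lambda_2+\lambda_4=1$, formula \eqref{eq:ab} has $A=1-\rho\tau^2$ and $B=0$. Hence, on $(0,1]$,
\[
Q_i=\frac{1-\rho\tau^2}{1-\rho\tau s_i}\,H_{-i}\qquad\text{and}\qquad F=(1-\rho\tau^2)H.
\]
As $Q_i$ is a constant multiple of $H_{-i}$, these bids are optimal within $[0,1]$.

\emph{Bids above $1$.} These are made by the value $4$. Let $G_i(x)=(1+t(x)s_i)/(1+t(x))$, where $t$ decreases from $t(1)=\tau/2$ to $0$. Only the signal $-1$ bids here. Write $Q^\pm$ for $Q_i$ given $s_i=\pm1$. The probability $Q^-$ increases strictly and continuously to $1$ as $t$ decreases to $0$. So we can choose $t(x)$ to keep $(4-x)Q^-(x)$ constant until $t$ reaches $0$, which happens at some $x<4$.

By \eqref{eq:ab}, $Q^+/Q^-$ is proportional to $(A+B)/(A-B)$, where $B=\rho(2t-\tau)\le0$ vanishes at $x=1$. So $(4-x)Q^+(x)\le3Q^+(1)$. For either signal, then, no bid above $1$ is better than $1$ for the value $4$, and the same follows for lower values. The bids above $1$ that are actually made are exactly as good as $1$. We thus have a correlated equilibrium, and $F\ne H$. \qed
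\end{proof}

This prior is self-similar near $0$, so each $V_i(t)$ is within a constant factor of a power of $t$. Such a bound is therefore not a substitute for Definition~\ref{def:tame}.

\appendix

\section{Missing Proofs}

\noindent{\bf Proof of Lemma~\ref{lem:exist}:}
Consider a sequence of independent strategy profiles without overbidding, whose priors converge and which satisfy \eqref{eq:ce} up to an error tending to zero. Pass to a subsequence along which the joint law of the values, the bids and the winner converges weakly. In the limit the pairs $(v_i,b_i)$ are independent, nobody overbids, and the winner is a highest bidder.

The left side of \eqref{eq:ce} converges. The functions $Q_i$ converge at the continuity points of their limit, and the $U_i$ are $1$-Lipschitz. So the limit inferior of the right side is at least its value in the limit profile. The limit therefore satisfies \eqref{eq:ce}, which proves the second claim.

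For existence, round the values down to multiples of $1/k$. Allow only bids that are such multiples and do not exceed the value, and break ties uniformly. This finite game has a Nash equilibrium. It satisfies \eqref{eq:ce} up to $1/k$, because a deviation to $x<v_i$ can be replaced by the first grid point above $x$. Now let $k\to\infty$. \qed

\medskip
\noindent{\bf Proof of Lemma~\ref{lem:nash}:}
Here $Q_i=H_{-i}$ and $m_i\le\gamma$. By upper semicontinuity, every $b>\gamma$ in the support of $H_i$ maximizes $(v-x)H_{-i}(x)$ for some $v>b$. Consequently,
\begin{equation}\label{eq:supp}
H_{-i}(b)=\bar Q_i(b),\qquad\text{and}\qquad H_{-i}(x)<H_{-i}(b)\ \text{ for all }x<b.
\end{equation}

Suppose that $H_i$ has an atom at $b>\gamma$. By \eqref{eq:tie}, nobody else has one there. For $j\ne i$, the function $H_{-j}$ jumps at $b$ while $\bar Q_j$ is continuous. So $H_{-j}<\bar Q_j$ just below $b$, and $j$ does not bid there. Then $H_{-i}$ is constant on some $(b-\eta,b]$, contrary to \eqref{eq:supp}. Thus there are no atoms above $\gamma$.

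The support of $H$ has no gap, since \eqref{eq:supp} would fail at its right end. So each $x\in(\gamma,\beta]$ is in the support of some $H_i$. By \eqref{eq:supp}, $x\in A_j$ for some $j\ne i$. Applying \eqref{eq:supp} to $j$ gives $x\in A_l$ for some $l\ne j$. For $y>x$,
\[
\frac{H(y)}{H(x)}\le\frac{H_{-j}(y)}{H_{-j}(x)}\cdot\frac{H_{-l}(y)}{H_{-l}(x)}\le\frac{\bar Q_j(y)}{\bar Q_j(x)}\cdot\frac{\bar Q_l(y)}{\bar Q_l(x)}.
\]
So $\log H$, and with it each $\log H_i$, is locally Lipschitz. This proves (a).

Let $x\in(\gamma,\beta)$ be a point where all $H_j$ are differentiable. Put $h_j=H_j'(x)/H_j(x)$ and $\pi=\sum_jh_j$. If $x$ is in the support of $H_j$ and is optimal for $v$, then $\pi-h_j=1/(v-x)>0$, and
\begin{equation}\label{eq:tan}
H_{-j}(x)/H_{-j}(x+t)\ge1-(\pi-h_j)t\quad\text{for all }t>0.
\end{equation}
It follows that $\pi>0$, and that $J=\{j:h_j>0\}$ has $k\ge2$ elements. We have $\prod_{j\in J}H_{-j}=H^{k-1}\prod_{l\notin J}H_l$. So for $0<t<1/\pi$,
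\[
\Bigl(\frac{H(x)}{H(x+t)}\Bigr)^{k-1}\ge\prod_{j\in J}\bigl(1-(\pi-h_j)t\bigr)>\prod_{j\in J}(1-\pi t)^{1-h_j/\pi}=(1-\pi t)^{k-1},
\]
by Bernoulli's inequality. Hence $H(x)/H(x+t)>1-\pi t$ for all $t>0$. This also gives \eqref{eq:tan} for $j\notin J$.

Suppose that a locally Lipschitz function $f$ lies above its tangent to the right of almost every point. Then $(f(y)-f(x))/(y-x)$ is nondecreasing in $x<y$, so $f$ is convex. Thus each $1/H_{-i}$ is convex on $(\gamma,\infty)$, and $1/H$ is strictly convex on $(\gamma,\beta)$. This gives (c) and the monotonicity of $\psi_i$. Values above $\gamma$ have positive utility and so bid at least $\gamma$. Separation then follows as in Lemma~\ref{lem:env}(c). \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:tail}:}
Translate values and bids so that $\gamma=a=0$. We consider only small $x>0$. The letter $C$ and the constants in $O(\cdot)$ depend only on the prior. Relabel so that $V_1(0)=V_2(0)=0$, and choose $\Lambda>1$ with $V_l(\Lambda t-)\ge2V_l(t)$ for $l=1,2$ and small $t$.

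\emph{Step 1: $\psi_j(x)\le Cx$ for all $j$.} Let $w=\min\{\psi_1,\psi_2\}$. It tends to $0$ at $0$, because $H_1(0)=H_2(0)=0$. Suppose that $w(x)>6\Lambda x$, and let $y=\inf\{t:w(t)>w(x)/\Lambda\}\in(0,x]$. On $(y,x)$,
\[
H'/H\le H_{-1}'/H_{-1}+H_{-2}'/H_{-2}\le2/(5x),
\]
so $H(x)<2H(y)$. But for one $l\in\{1,2\}$,
\[
H_l(y)\le V_l(w(x)/\Lambda)\le V_l(w(x)-)/2\le H_l(x)/2,
\]
a contradiction.

So $\psi_l(x)\le6\Lambda x$ for some $l\in\{1,2\}$. With $x'=6\Lambda^2x$, this gives $H_l(x')\ge V_l(x')\ge2H_l(x)$. For $j\ne l$ we obtain $H_{-j}(x')\ge2H_{-j}(x)$. By the convexity of $1/H_{-j}$, it follows that $\psi_j(x)-x\le2(x'-x)$.

The upper bound in Definition~\ref{def:tame} holds for all players, trivially so if $V_j(0)>0$. Hence $V_j(x)\le H_j(x)\le CV_j(x)$ and $H_j(4x)\le CH_j(x)$. Since $G_j\ge V_j$, we also have $R_j\ge1/C$ and $S_j\ge1/C$ for almost every signal.

\emph{Step 2: the ratios are close to $1$ at many points.} Fix $\delta\in(0,1)$. Choose $\lambda>1$ with $V_j(\lambda t)\le(1+\delta)V_j(t-)$ for all $j$ and small $t$. If $R_j>1+\delta$, then
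\[
V_j(\varphi_j)>(1+\delta)V_j(\psi_j-)\ge V_j(\lambda\psi_j),
\]
so $\varphi_j>\lambda\psi_j$. Similarly, $R_j<1/(1+\delta)$ implies $\varphi_j<\psi_j/\lambda$. On the union $B_j$ of these two events, $|S_j'|\ge S_j(1-1/\lambda)/(Cx)$ by Step 1.

Put $g(x)=\sum_j\E[S_j|R_j-1|\,1_{B_j}]$. As $\int D\le1$, the function $g(x)/x$ is integrable at $0$. So for all small $t$, the interval $[t,2t]$ contains a point with $g\le\delta^2$. Call such points \emph{good}.

At a good point $\Pr[B_j]=O(\delta)$, and
\[
\E[R\,1_{R_j>1+\delta}]\le\E[S_jR_j1_{R_j>1+\delta}]=O(\delta).
\]
Hence $K=1+O(\delta)$. Also $\alpha_j\le\delta\,\E[S_j]+\delta^2$.

\emph{Step 3: $\E[S_j]=O(1)$.} Players $1$ and $2$ have positive utility, so by Lemma~\ref{lem:floor} they bid at least $0$. Thus $Q_j(0-)=0$ for all $j$, and $\bar Q_j(x)\le U_j(2x)/x\le2Q_j(2x)$. Take a good $y\in[2x,4x]$. Since $G_j\ge H_j/C$,
\[
\E[Q_j(2x)]\le\E[Q_j(y)]\le CF(y)/H_j(y)=CK(y)H_{-j}(y)=O(H_{-j}(x)).
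\]
This proves the bound.

Therefore $\Psi=O(\delta)$ at good points arbitrarily close to $0$. As $\Psi$ is monotone and $\delta$ is arbitrary, $\Psi(0+)\le0$. \qed

\medskip
\noindent{\bf Proof of Lemma~\ref{lem:over}:}
We first show, following \cite{FLN16}, that the price is at least $a$. Suppose that its essential infimum is $p_0<a$, and take $p_0<p<p'<(p_0+a)/2$. One of players $1$ and $2$ wins at a price at most $p$ with probability at most $F(p)/2$. By raising all his bids up to $p$ to $p'$, he gains at least
\[
\tfrac12F(p)\bigl((a-p')-(p'-p_0)\bigr)>0,
\]
a contradiction.

For $x>a$, the event that all values are at most $x$ has positive probability given the signals. On this event all bids are at most $x$, because the winner does not overbid. By conditional independence, $b_i\le\max\{v_i,a\}$ almost surely. In particular $Q_i>0$ above $a$. So values above $a$ have positive utility, and they bid at least $a$.

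Now let every value $v\le a$ bid $v$. The winner's bid is unchanged and is still the highest. Each $Q_i$ is unchanged on $[a,\infty)$. It vanishes below $a$, since players $1$ and $2$ now always bid at least $a$. Hence no $U_i$ increases, and \eqref{eq:ce} still holds. \qed

\end{document}
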